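\documentclass[12pt]{article}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}

\renewcommand\P{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\G{{\mathbb G}}
\newcommand\cN{{\mathcal N}}
\newcommand\cY{{\mathcal Y}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cK{{\mathcal K}}
\newcommand\fn{{\mathfrak n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sharp return probabilities on nilpotent-by-abelian groups
and instability of the polynomial exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The return probability of a symmetric finitely supported random walk is
determined up to a bounded factor on polycyclic groups $N\rtimes\Z^k$.
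Here $N$ is nilpotent of any step, $k$ is arbitrary, and the action is
semisimple and non-degenerate on the abelianisation of $N$. The order is
$n^{\nu/6}\exp(-\kappa n^{1/3})$, where $\kappa$ and the integer $\nu$ come
from a convex minimisation problem over polytopes. For non-abelian $N$ the
exponent $\nu$ need not be an invariant of the group: simple random walks on
one polycyclic group can have arbitrarily many different exponents.

60B15, 60G50, 20F69, 43A80;
return probability,
polycyclic group,
perpetuity,
Dirichlet eigenvalue,
Littlewood--Paley decomposition,
instability of the exponent

\section{Introduction}

Let $N$ be a lattice in a simply connected nilpotent Lie group $\cN$ with Lie
algebra $\fn$. Let $\Z^k$, $k\ge1$, act on $\cN$ by automorphisms
$v\mapsto v^x$ which preserve $N$. The polycyclic group
$\Gamma=N\rtimes\Z^k$ has the product $(v,x)(w,y)=(vw^x,x+y)$.

Let $\mu$ be a symmetric probability measure whose support is finite and
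generates $\Gamma$, and let $(B,A)$ and $(B_n,A_n)$, $n\ge1$, be independent
with law $\mu$. The random walk started at $(e,S_0)$ is $(D_n,S_n)$, where
\begin{equation}\label{walk}
S_n=S_0+A_1+\ldots+A_n,\qquad D_n=B_1^{S_0}B_2^{S_1}\cdots B_n^{S_{n-1}}.
\end{equation}
Thus $D_n$ is a driftless perpetuity with values in a nilpotent group. We
study the return probability $p_n:=\mu^{*n}(e)$ for large even $n$.

On every polycyclic group of exponential growth, $-\log p_n$ is of order
$n^{1/3}$. The upper bound on $p_n$ goes back to Varopoulos, see Hebisch and
Saloff-Coste \cite{HS}, and the lower bound is due to Alexopoulos \cite{A}.
Other solvable groups are treated by Coulhon et al. \cite{CGP}, Pittet and
Saloff-Coste \cite{PS2003} and Tessera \cite{T}, and the spectral distribution
by Bendikov et al. \cite{BPS}. In these results the two bounds on $p_n$ differ
by a factor $\exp(Cn^{1/3})$. Exact asymptotics of the form
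$c_1n^{1/6}\exp(-c_2n^{1/3})$ were obtained for particular walks on
lamplighter groups by Revelle \cite{R} and by Bartholdi and Woess \cite{BW}.

This leaves two questions about polycyclic groups. What is the true order of
$p_n$? Is the factor in front of the stretched exponential determined by the
group? The rough order of decay is a group invariant, by Pittet and
Saloff-Coste \cite{PS2000}. For asymptotics of the form $C\varrho^nn^{-a}$,
invariance of $a$ was conjectured by Gerl \cite{Gerl} and disproved by
Cartwright \cite{Ca} on non-amenable free products.

We answer the first question under the condition below, and we answer the
second one in the negative. If $\chi$ is a joint eigenvalue of a linear action
of $\Z^k$, then the linear form $x\mapsto\log|\chi(x)|$ is called a
{\it Lyapunov form}. Throughout the paper we assume:
\begin{enumerate}
\item[(H)] the action on $\fn$ is diagonalisable over $\mathbb C$, and the
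Lyapunov forms of $\fn/[\fn,\fn]$ are non-zero and span the dual of $\R^k$.
\end{enumerate}
Zero forms are allowed on $[\fn,\fn]$.

The walk returns by keeping $S_n$ inside a polytope of size $n^{1/3}$. As in
the trapping problem of Donsker and Varadhan \cite{DV}, two costs compete.
One is the Dirichlet eigenvalue of the polytope. The other is the logarithm
$V$ of the number of values left available to $D_n$. Because of commutators,
$V$ is only piecewise linear in the positions of the faces, and two situations
occur:
\begin{enumerate}
\item[(i)] $V$ is linear near the optimal polytope, and each parameter of its
shape contributes a factor $n^{1/6}$;
\item[(ii)] the optimum lies at a corner of $V$, which may lock some of these
parameters.
\end{enumerate}
Which situation occurs depends on $\mu$.

The main work is in the upper bound. We decompose functions on $\cN$ according
to their logarithmic frequencies. Each piece then sees the homogeneous walk
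$S_n$ in a polytope, up to an error which decays exponentially with the
distance from the faces. For scalar perpetuities, such asymptotic homogeneity
on the logarithmic scale is exploited by Goldie \cite{Go} and Korshunov
\cite{Ko}. Here the frequencies do not commute, and we control this by the
methods of Christ \cite{Ch}, Ricci and Stein \cite{RS} and Stein and Street
\cite{SS}.

Section \ref{sec:main} contains the main theorem and the examples of
instability. Sections \ref{sec:polytope} and \ref{sec:soft} deal with
eigenvalues of polytopes, first in the continuum and then on the lattice. The
lower bound is proved in Section \ref{sec:lower}. The frequency decomposition
is built in Section \ref{sec:LP} and applied to the upper bound in Section
\ref{sec:upper}.

\section{Sharp order and instability of the exponent}
\label{sec:main}

We write $c$, $C$ for positive constants which may change from line to line,
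and $a\asymp b$ if $cb\le a\le Cb$. Equip $\R^k$ with the scalar product for
which $\E\langle A,y\rangle^2=2|y|^2$.

The algebra $\fn$ is the direct sum of the Lyapunov spaces $\fn_\alpha$, and
$[\fn_\alpha,\fn_{\alpha'}]\subset\fn_{\alpha+\alpha'}$. Choose
$X_j\in\fn_{\alpha_j}$, $1\le j\le J$, which project to a basis of
$\fn/[\fn,\fn]$. Write $\alpha_j=c_j\langle u_{i(j)},\cdot\rangle$, where
$c_j>0$ and $u_1,\ldots,u_m$ are the distinct unit vectors which occur.

Consider a basis of $\fn$ made of the $X_j$ and their iterated brackets, and
let $n_j$ be the total number of occurrences of $X_j$ in it. The action
preserves volume, so
\begin{equation}\label{nj}
n_j\ge1\ \mbox{ for all }j,\qquad \sum_jn_j\alpha_j=0.
\end{equation}
Taking the maximum over all such bases, define for $\ell\in\R^J$ and
$h\in\R^m$
$$
W(\ell):=\max\sum_jn_j\ell_j,\qquad
V(h):=W\bigl(c_1h_{i(1)},\ldots,c_Jh_{i(J)}\bigr).
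$$
Given $h$, put
$$
t_i(x):=h_i-\langle u_i,x\rangle,\quad t(x):=\min_it_i(x),\quad
P(h):=\{x\in\R^k:t(x)>0\}.
$$
By \eqref{nj} and (H), the polytope $P(h)$ is bounded. Let $\cD$ be the open
convex cone of those $h$ for which it is non-empty. For $h\in\cD$, let
$\rho(h):=\max t$ be the inradius and $E(h)$ the principal Dirichlet
eigenvalue of $-\Delta$ in $P(h)$. Set $E=\infty$ outside $\cD$.

Translation of $P(h)$ by $y$ adds the vector $(\langle u_i,y\rangle)_{i\le m}$
to $h$. Let $\cY\subset\R^m$ be the orthogonal complement of these vectors,
and let $h^\perp$ be the projection of $h$ to $\cY$. Then $\dim\cY=m-k$, and
$V$, $E$, $\rho$ depend on $h^\perp$ only. Translating a point of $P(h)$ to
the origin, we see that
\begin{equation}\label{size}
|h^\perp|\le CV(h),\qquad P(h^\perp)\subset\{|x|\le C|h^\perp|\},
\qquad h\in\cD.
\end{equation}
Fix $z\in\Z^k$ with $|\alpha_j(z)|\ge1$ for all $j$. A point $x\in P(h)$ is
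within distance $Ct(x)$ of the boundary in one of the directions $\pm z$.
Hence chords parallel to $z$ have length at most $C\rho(h)$, and
$E(h)\ge c\rho(h)^{-2}$.

The function $E$ is convex by Theorem \ref{thm:convex} below. The bounds just
obtained show that
$$
F:=V+E
$$
attains its minimum over $\cY$ at some $h_*\in\cD$; uniqueness will follow
from \eqref{F.below}. Denoting the one-sided directional derivative by $F'$,
set
$$
\kappa:=F(h_*),\qquad \cC:=\{\tau\in\cY:F'(h_*;\tau)=0\},\qquad
\nu:=\dim\cC.
$$
The convex cone $\cC$ contains $\pm h_*$, so $1\le\nu\le m-k$.

\begin{Theorem}\label{thm:main}
Let {\rm(H)} hold and let $\mu$ be symmetric with finite generating support.
Then, for all even $n\ge2$,
\begin{equation}\label{main}
p_n\asymp n^{\nu/6}\exp(-\kappa n^{1/3}).
\end{equation}
\end{Theorem}

The right side depends on $\mu$ only through the covariance of $A$. So two
walks with the same covariance have return probabilities of bounded ratio,
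whereas the comparison in \cite{PS2000} involves a change of time scale. We do
not prove that the ratio of the two sides of \eqref{main} converges, and we do
not treat polycyclic groups outside (H).

If $V$ is linear, then $\nu=m-k$, because $E$ is differentiable (Lemma
\ref{lem:E}). This covers abelian $N$, and also triangular matrices over
number rings. Indeed, take a number field with $r\ge2$ archimedean places, and
let $N$ be the group of $q\times q$ unitriangular matrices over its integers.
Let $\Z^k$ consist of the matrices ${\rm diag}(a_1,\ldots,a_{q-1},1)$ with
$a_p$ in a torsion-free subgroup of finite index in the units. Here
$m=r(q-1)$ and $k=(r-1)(q-1)$. A non-zero bracket lies in one matrix entry at
one place, and this determines which superdiagonal entries it involves. Hence
$V$ is linear and $\nu=q-1$ for every $\mu$.

In general, however, $\nu$ depends on the walk.

\begin{Theorem}\label{thm:unstable}
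For every $k\ge2$ there is a torsion-free polycyclic group with finite
symmetric generating sets $\Sigma_1,\ldots,\Sigma_k$ such that the simple
random walk defined by $\Sigma_\nu$ satisfies, for even $n$ and some
$\kappa_\nu>0$,
$$
p_n\asymp n^{\nu/6}\exp(-\kappa_\nu n^{1/3}),\qquad \nu=1,\ldots,k.
$$
After adding suitable holding probabilities, all $k$ walks have the same
constant $\kappa$ and keep their different exponents.
\end{Theorem}

\begin{proof}
Let $N=(\Z^2)^k\times\Z$ be the Heisenberg group with the product
$$
(v,s)(v',s')=\Bigl(v+v',\ s+s'+\sum_{p=1}^k\det(v_p,v_p')\Bigr).
$$
Let $x\in\Z^k$ fix $s$ and multiply $v_p$ by
$\bigl(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\bigr)^{x_p}$. The Lyapunov
forms of the abelianisation are $\pm\theta x_p$ with
$\theta=\log\frac{3+\sqrt5}2$, so (H) holds.

The polytopes are boxes. Their side lengths $a_1,\ldots,a_k$, measured in the
standard coordinates of $\Z^k$, are linear coordinates on $\cY$. A basis of
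brackets consists of the $2k$ eigenvectors $X_p^\pm$ and one of the brackets
$[X_p^+,X_p^-]$. If the coordinates of $A$ are uncorrelated with variances
$\sigma_p^2$, then
\begin{equation}\label{F.ex}
F=\theta\Bigl(\sum_pa_p+\max_pa_p\Bigr)
+\frac{\pi^2}2\sum_p\frac{\sigma_p^2}{a_p^2}.
\end{equation}

Fix $1\le q\le k$. Take a finite symmetric generating set of $N$, all the
vectors $\pm e_p\in\Z^k$, and the vectors $\pm2e_p$ with $p\le q$. For some
$\sigma>0$, the simple random walk has $\sigma_p^2=5\sigma^2$ if $p\le q$ and
$\sigma_p^2=\sigma^2$ if $p>q$. Consider the box with
$$
a_p^3=\frac{5\pi^2\sigma^2}{\theta(1+1/q)}\ \mbox{ for }p\le q,\qquad
a_p^3=\frac{\pi^2\sigma^2}{\theta}\ \mbox{ for }p>q.
$$
Its longest sides are exactly the first $q$. So the derivative of
\eqref{F.ex} at this box in the direction $\tau$ equals
$$
\theta\Bigl(\max_{p\le q}\tau_p-\frac1q\sum_{p\le q}\tau_p\Bigr)\ge0.
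$$
Hence the box is optimal, $\cC=\{\tau_1=\ldots=\tau_q\}$ and $\nu=k-q+1$. Now
apply Theorem \ref{thm:main}. Finally, replacing $\mu$ by
$(1-s)\delta_e+s\mu$ multiplies all the variances by $s$. This multiplies
$\kappa$ by $s^{1/3}$ and preserves $\nu$.
\end{proof}

For $k=2$, minimisation of \eqref{F.ex} locates the transition. The factor is
$n^{1/6}$ if $1/2<\sigma_1^2/\sigma_2^2<2$, and $n^{1/3}$ otherwise.

\section{The principal eigenvalue of a polytope}
\label{sec:polytope}

We need quadratic bounds for $E$ from both sides. The polytope need not be
simple, so its combinatorial type may change under small perturbations. We
use the following known facts.

\begin{Theorem}[\cite{BL}; {\cite[Corollary 1.4, Theorem 1.5]{AC}}]
\label{thm:convex}
The principal Dirichlet eigenvalue is convex with respect to Minkowski
combinations of bounded convex domains. In such a domain of diameter $D$, the
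gap between the first two eigenvalues is at least $3\pi^2/D^2$, and the
positive eigenfunction $\varphi$ satisfies
$-\nabla^2\log\varphi\ge\pi^2D^{-2}I$.
\end{Theorem}

As $P((h+h')/2)\supset(P(h)+P(h'))/2$, the function $E$ is convex. In the next
lemma the first order term is the Hadamard formula, see Jerison \cite{J}. The
last step of the proof follows Colesanti's infimal convolution argument
\cite{Co}.

\begin{Lemma}\label{lem:E}
Let $h\in\cD$, let $\varphi$ be the positive normalised eigenfunction of
$P=P(h)$, and put $\partial_iP:=\overline P\cap\{t_i=0\}$. Then
$$
\mathcal R(\tau):=E(h+\tau)-E(h)+\sum_i\tau_i\int_{\partial_iP}|\nabla\varphi|^2
=O(|\tau|^2)\quad\mbox{as }\tau\to0.
$$
If every $\partial_iP$ has positive area, then
$\mathcal R(\tau)\ge c|\tau|^2$ for small $\tau\in\cY$.
\end{Lemma}

\begin{proof}
Put $s=|\tau|$, and mark the objects related to $h+\tau$ by the index $\tau$.
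Eigenfunctions are extended by zero unless stated otherwise.

{\it Step 1: local bounds.} The function $\varphi$ is bounded. Comparison with
a concave quadratic function of $t_i$ gives $\varphi\le Ct$, so $\varphi$ is
Lipschitz by interior estimates.

Let $r(x)$ be the second smallest of the numbers $t_i(x)$. If $u_i\ne\pm u_j$,
then $\{t_i>0,t_j>0\}$ is a wedge of opening less than $\pi$. Take polar
coordinates $(\varrho,\vartheta)$ about its edge, with $\vartheta=0$ on the
bisector. For small $\delta>0$, the function
$\varrho^{1+\delta}\cos((1+2\delta)\vartheta)$ is non-negative on $\overline P$
and has Laplacian at most $-c$ in $P$. If $u_i=-u_j$, then
$\max(t_i,t_j)\ge c$. So the maximum principle gives
$\varphi\le Cr^{1+\delta}$.

Odd reflection in the nearest face extends $\varphi$ as an eigenfunction to
the ball of radius $r(x)$ about $x$. Hence
\begin{equation}\label{edge}
|\nabla\varphi|\le Cr^\delta,\qquad |\nabla^2\varphi|\le Cr^{\delta-1}.
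\end{equation}
The corresponding bounds for $\varphi_\tau$ are uniform in small $\tau$.

{\it Step 2: $\|\varphi_\tau-\varphi\|_\infty\le Cs$.} Let
$P':=\{t>2s\}\subset P\cap P_\tau$, with principal eigenvalue $E'$. By
dilation, $E$, $E_\tau$ and $E'$ differ by $O(s)$. Let $f$ be $\varphi$ or
$\varphi_\tau$; it is $O(s)$ outside $P'$. Subtract from $f$ the harmonic
function in $P'$ with the same boundary values. This gives
$f_0\in H^1_0(P')$ with $f-f_0=O(s)$ and $(\Delta+E')f_0=O(s)$. By the
spectral gap, positivity and normalisation, $f$ is within $O(s)$ in $L^2$ of
the ground state of $P'$.

So $g=\varphi_\tau-\varphi$ has $L^2$ norm $O(s)$. It also satisfies
$(\Delta+E)g=O(s)$ in $P'$ and $g=O(s)$ outside $P'$. The claim follows from
the global bound for subsolutions \cite[Theorem 8.15]{GT}.

{\it Step 3: the expansion.} By Green's formula,
$$
(E_\tau-E)\int_{P'}\varphi\varphi_\tau
=\int_{\partial P'}(\varphi_\tau\partial_n\varphi-\varphi\partial_n\varphi_\tau),
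$$
and the integral on the left is $1+O(s)$. The part of $\partial P'$ where
$r\le20s$ has area $O(s)$ and contributes $O(s^2)$. At the other points of the
$i$th face, \eqref{edge} gives
$$
\varphi=-2s\,\partial_n\varphi+O(s^2r^{\delta-1}),\qquad
\varphi_\tau=-(2s+\tau_i)\partial_n\varphi_\tau+O(s^2r^{\delta-1}).
$$
By Step 2, the odd extensions of $\varphi$ and $\varphi_\tau$ differ by $O(s)$
on the ball of radius $r/2$. Therefore
$|\nabla\varphi_\tau-\nabla\varphi|\le Cs/r$, and the integrand equals
$-\tau_i(\partial_n\varphi)^2+O(s^2r^{\delta-1})$. Moving the point onto
$\partial_iP$ produces an error of the same order. The integrals of
$r^{\delta-1}$ over the faces are bounded, so $\mathcal R(\tau)=O(s^2)$.

{\it Step 4: non-degeneracy.} By convexity, $\mathcal R\ge0$. Suppose that
$\mathcal R(\tau)=o(s^2)$ along a sequence with $s\to0$ and
$\tau/s\to\sigma\in\cY$. Then $\overline E:=(E+E_\tau)/2$ satisfies
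$\overline E-E_{\tau/2}\le\mathcal R(\tau)/2=o(s^2)$. By Step 2, we may assume
that $(\varphi_\tau-\varphi)/s\to w$ smoothly on compact subsets of $P$.

Put $v=-\log\varphi$ and $v_\tau=-\log\varphi_\tau$. By Theorem
\ref{thm:convex}, their Legendre transforms $v^*$ and $v_\tau^*$ are smooth on
$\R^k$, with positive definite Hessians $U(p)$ and $U_\tau(p)$. The eigenvalue
equations read $\tr U^{-1}=E+|p|^2$ and $\tr U_\tau^{-1}=E_\tau+|p|^2$.

Let $\widetilde v$ be the Legendre transform of $(v^*+v_\tau^*)/2$. It is
smooth in $(P+P_\tau)/2\subset P_{\tau/2}$ and tends to infinity at the
boundary. The function $\widetilde\varphi=e^{-\widetilde v}$ solves
$$
-\Delta\widetilde\varphi=(\overline E-D(\nabla\widetilde v))\widetilde\varphi,
\qquad
D:=\tr\Bigl[\frac{U^{-1}+U_\tau^{-1}}2-\Bigl(\frac{U+U_\tau}2\Bigr)^{-1}\Bigr]\ge0.
$$
Multiply by $(\widetilde\varphi-\eta)^+\in H_0^1(P_{\tau/2})$, integrate and
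let $\eta\downarrow0$. We get
$$
\int D(\nabla\widetilde v)\widetilde\varphi^2
\le(\overline E-E_{\tau/2})\int\widetilde\varphi^2=o(s^2).
$$
On compact sets $U_\tau\to U$ uniformly, and so $D\ge c|U_\tau-U|^2$. Thus the
Hessian of $(v_\tau^*-v^*)/s$ tends to zero in $L^2_{\rm loc}$. The function
itself tends locally uniformly to $(w/\varphi)\circ\nabla v^*$, which must then
be affine. In other words, $w=a\varphi-\langle y,\nabla\varphi\rangle$ for some
$a\in\R$ and $y\in\R^k$.

Near an interior point of $\partial_iP$, the functions
$(\varphi_\tau(\cdot+\tau_iu_i)-\varphi)/s$ vanish on $\partial_iP$, and they
are bounded in $P$ together with their Laplacians. So they are uniformly
$O(t_i)$, and their limit $w+\sigma_i\partial_n\varphi$ vanishes on
$\partial_iP$. Hopf's lemma gives $\sigma_i=\langle u_i,y\rangle$ for all $i$.
This is impossible for a unit vector $\sigma\in\cY$.
\end{proof}

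Being convex and differentiable, $E$ is $C^1$ on $\cD$. By \eqref{nj} we have
$V'(h_*;-e_i)<0$, while $F'(h_*;-e_i)\ge0$. Therefore
\begin{equation}\label{active}
\frac{\partial E}{\partial h_i}(h_*)<0\quad\mbox{for all }i,
\end{equation}
and both parts of Lemma \ref{lem:E} apply at $h_*$. The function
$F'(h_*;\cdot)$ is non-negative and is a maximum of finitely many linear
forms, so on $\cY$ it is comparable to $\dist(\cdot,\cC)$. Since $V$ is
piecewise linear and $\mathcal R$ is convex, we conclude that
\begin{align}
F(h_*+\tau)&\le\kappa+C|\tau|^2&&\mbox{for small }\tau\in\cC,\label{F.above}\\
F(h_*+\tau)&\ge\kappa+c\dist(\tau,\cC)+c|\tau|^2
&&\mbox{for bounded }\tau\in\cY.\label{F.below}
\end{align}

\section{Random walk between soft walls}
\label{sec:soft}

Fix $\gamma\in(0,1)$. For $h\in\R^m$ consider the quadratic form on
$\ell^2(\Z^k)$
\begin{equation}\label{K}
K_h(u):=\frac12\sum_x\frac{\E|u(x+A)-u(x)|^2}{1+\gamma^{-1}e^{-\gamma t^+(x)}}
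+\gamma\sum_{x\notin P(h)}|u(x)|^2.
\end{equation}
We denote its operator by $K_h$ too, and its min-max values by
$\lambda_1(h)\le\lambda_2(h)\le\ldots$ At most $|P(h)\cap\Z^k|$ of them are
less than $\gamma$. Let $\Pi_h$ be the transition matrix of $S_n$ killed
outside $P(h)$. It is symmetric with non-negative entries, and
$K_h\le1-\Pi_h$ on functions supported in $P(h)$. Hence
\begin{equation}\label{Pi}
\|\Pi_h\|\le e^{-\lambda_1(h)}.
\end{equation}

\begin{Lemma}\label{lem:soft}
For $h\in\cD$ we have $\lambda_1(h)\ge c(1+\rho(h))^{-2}$. Let
$\cK\subset\cD\cap\cY$ be compact. Then, for all large $L$ and all $h$ with
$h^\perp\in L\cK$,
$$
\lambda_1(h)\ge E(h)-CL^{-3},\qquad \lambda_2(h)\ge E(h)+cL^{-2},
$$
and there is a unit vector $\Phi$ such that
$$
0\le\Phi\le CL^{-1-k/2}t^+,\qquad
\langle\Phi,\Pi_h\Phi\rangle\ge1-E(h)-CL^{-3}.
$$
\end{Lemma}

\begin{proof}
The support of $A$ generates $\Z^k$, so
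$\sum_x|u(x+y)-u(x)|^2\le C_yK_h(u)$ for every $y\in\Z^k$. Hardy's inequality
on the lines $x+\Z z$ then gives
\begin{equation}\label{Hardy}
\sum_x\frac{|u(x)|^2}{(1+t^+(x))^2}\le CK_h(u),
\end{equation}
which proves the first claim.

Suppose the bound on $\lambda_2$ fails. After lattice translations, there is a
sequence $L\to\infty$ with $h/L\to h_0\in\cK$ and
$\limsup L^2\lambda_2(h)\le E(h_0)$. Rescale the first two eigenvectors by $L$
to orthonormal step functions on $\R^k$. Their mass outside $P(h/L)$ tends to
zero and their difference quotients are bounded in $L^2$. By the
Kolmogorov--Riesz theorem, a subsequence converges to an orthonormal pair in
$H^1_0(P(h_0))$. The denominators in \eqref{K} tend to $1$ locally uniformly in
$P(h_0)$. By weak lower semicontinuity, $\int|\nabla f|^2\le E(h_0)\int|f|^2$
on the span of this pair. This contradicts the simplicity of $E(h_0)$.

Now let $\varphi$ be the positive eigenfunction of $P(h)$ with maximum $L$,
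extended by zero, and write $E=E(h)$. It is Lipschitz uniformly in $L$, and
interior estimates give $|\nabla^4\varphi|\le Ct^{-3}$. By Taylor's formula and
the symmetry of $A$,
$$
|(K_h-E)\varphi|\le C(1+t^+)^{-3}\quad\mbox{on }\Z^k,
$$
and the left side vanishes for $t<-C$. The same bound holds on $P(h)$ with
$1-\Pi_h$ in place of $K_h$. Each layer $\{s\le t<s+1\}$, $s\ge-C$, contains
$O(L^{k-1})$ lattice points, and $\sum_x\varphi(x)^2\asymp L^{k+2}$. So the
normalised restriction $\Phi$ of $\varphi$ to $\Z^k$ has the stated
properties. Using \eqref{Hardy}, we also get for every $u$
$$
|\langle\Phi,(K_h-E)\Phi\rangle|\le CL^{-3},\qquad
|\langle u,(K_h-E)\Phi\rangle|\le CL^{-3/2}K_h(u)^{1/2}.
$$

Take for $u$ the component of $\Phi$ orthogonal to the first eigenvector of
$K_h$. The bound on $\lambda_2$ gives
$\langle u,(K_h-E)\Phi\rangle=K_h(u)-E\|u\|^2\ge cK_h(u)$. Hence
$K_h(u)\le CL^{-3}$ and $\|u\|^2\le C/L$. It remains to note that
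$$
(1-\|u\|^2)(\lambda_1(h)-E)\ge\langle\Phi,(K_h-E)\Phi\rangle-K_h(u)\ge-CL^{-3}.
$$
\end{proof}

\section{Lower bound}
\label{sec:lower}

We first record a consequence of (H). Multiplication of each $\fn_\alpha$ by
$e^{\alpha(x)}$ is an automorphism of $\fn$. It differs from the action of $x$
by an element of a fixed compact group of automorphisms. Also, the $X_j$
generate $\fn$. So, for every compact $O\subset\cN$, each element of $O^x$ is a
product of a bounded number of factors
\begin{equation}\label{factors}
\exp(ye^{\alpha_j(x)}X_j),\qquad |y|\le1,\quad j\le J,
\end{equation}
uniformly in $x$. Conversely, all these factors belong to $O^x$ if $O$ is large
enough.

Fix a bounded measurable set $\Omega$ such that $\cN$ is the disjoint union of
the sets $v\Omega$, $v\in N$. Normalise Haar measure by $|\Omega|=1$. Every
$\Omega^x$ is then also a fundamental domain of measure $1$.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
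Since $p_{2n}$ is positive and non-increasing, it is enough to bound $p_{2n}$
for large even $n$. Put $L=(2n)^{1/3}$ and consider those $h$ for which
\begin{equation}\label{good.h}
h^\perp=Lh_*+\sigma,\qquad \sigma\in\cC,\quad|\sigma|\le\sqrt L.
\end{equation}
By \eqref{F.above}, they satisfy $V(h)+2nE(h)=LF(h/L)\le\kappa L+C$.

Take $\gamma\le\min_jc_j$ and put $w=e^{-\gamma t}$. Given $M$, let
$\mathcal A_h$ be the event that
$$
h_i-M\le\max_{0\le s\le n}\langle u_i,S_s\rangle<h_i\ \mbox{ for all }i,
\qquad\sum_{s=0}^nw(S_s)\le M.
$$
With $\Phi$ from Lemma \ref{lem:soft}, define
$$
\Q_h:=\sum_{x,y}\Phi(x)\Phi(y)\P_x\{\mathcal A_h,\ S_n=y\},
$$
where $\P_x$ refers to $S_0=x$. The pointwise bound on $\Phi$ gives
$\langle w\Phi,\Pi_h\Phi\rangle\le CL^{-3}$. So the symmetric matrix
$\widetilde\Pi=e^{-w}\Pi_he^{-w}$ satisfies
$\langle\Phi,\widetilde\Pi\Phi\rangle\ge1-E(h)-CL^{-3}$. Apply Jensen's
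inequality, and then separate the paths in $P(h)$ which violate one of the
conditions of $\mathcal A_h$:
$$
ce^{-nE(h)}\le\langle\Phi,\widetilde\Pi^n\Phi\rangle
\le\Q_h+e^{-M}\|\Pi_h\|^n+\sum_i\|\Pi_{h-Me_i}\|^n.
$$
By \eqref{active}, $nE(h-Me_i)\ge nE(h)+cM$ for large $n$. By \eqref{Pi} and
Lemma \ref{lem:soft}, the last two terms are then at most
$Ce^{-cM}e^{-nE(h)}$, with constants independent of $M$. We can thus fix $M$ so
that $\Q_h\ge ce^{-nE(h)}$ for all large $n$.

Next we count the values of $D_n$ on $\mathcal A_h$. Let $\G$ be the free
nilpotent Lie group of the same step as $\cN$, with generators
$Y_1,\ldots,Y_J$ and a left-invariant Riemannian metric. Let $\pi:\G\to\cN$ be
the homomorphism given by $Y_j\mapsto e^{c_jh_{i(j)}}X_j$. If $x\in P(h)$, then
each factor \eqref{factors} is the image of an element within distance $Cw(x)$
of the identity. By \eqref{walk}, on $\mathcal A_h$ the set $D_n\Omega^{S_0}$
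is contained in the image of a fixed ball of $\G$. In exponential coordinates
$\pi$ is linear and its maximal minors are $O(e^{V(h)})$. So this image has
measure $O(e^{V(h)})$, and for a given $S_0$ there are at most $Ce^{V(h)}$
possible values of $D_n$. Two applications of the Cauchy--Schwarz inequality
yield
\begin{equation}\label{one.h}
\sum_{x,y,v}\P_x\{\mathcal A_h,\ S_n=y,\ D_n=v\}^2
\ge ce^{-V(h)}\Q_h^2\ge ce^{-\kappa L}.
\end{equation}

The events $\mathcal A_h$ and $\mathcal A_{h'}$ are disjoint if
$\max_i|h_i-h_i'|>M$. Let $\Lambda\subset\Z^k$ be a cube of side much larger
than $L$. We can choose at least $c|\Lambda|L^{\nu/2}$ vectors $h$ which are
separated in this way and satisfy \eqref{good.h} and
$P(h)\cap\Z^k\subset\Lambda$. Summing \eqref{one.h} over them and using the
symmetry of $\mu$, we obtain
$$
|\Lambda|p_{2n}=\sum_{x\in\Lambda}\sum_{y,v}\P_x\{S_n=y,\ D_n=v\}^2
\ge c|\Lambda|L^{\nu/2}e^{-\kappa L}.
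$$
\end{proof}

\section{Logarithmic frequencies}
\label{sec:LP}

Let $R$ be the right regular representation, $R(w)f(v)=f(vw)$, on $L^2(\cN)$ or
on $\ell^2(N)$. For a Schwartz function $\omega$ on $\R$ and $Z\in\fn$, put
$$
\omega[Z]:=\int\omega(y)R(\exp yZ)\,dy.
$$
The next smoothing estimate is of the type proved in \cite{Ch,RS}. We include
the proof because we need uniformity in the vectors $Z_a$.

\begin{Lemma}\label{lem:smooth}
Given Schwartz functions $\omega_1,\ldots,\omega_r$, there are
$C,\varepsilon>0$ with the following property. Let $Z_1,\ldots,Z_r\in\fn$ be
arbitrary. Let $Z$ be a linear combination of these vectors and their iterated
brackets, with coefficients at most $\delta$ in absolute value. Then
$$
\bigl\|(R(\exp Z)-1)\,\omega_1[Z_1]\cdots\omega_r[Z_r]\bigr\|\le C\delta^\varepsilon.
$$
\end{Lemma}

\begin{proof}
We may assume $\delta\le1$. Put $T=\omega_1[Z_1]\cdots\omega_r[Z_r]$. Let $\G$
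be the free nilpotent group of the same step as $\cN$ on $Y_1,\ldots,Y_r$, and
let $\pi:\G\to\cN$ be given by $Y_a\mapsto Z_a$. Then
$\exp Z=\pi(\exp\delta Y)$ with $|Y|\le C$. For an integer $q$,
$$
(TT^*)^q=\int_{\R^{2rq}}\varrho(y)R(\pi\Xi(y))\,dy,
$$
where $\varrho$ is a Schwartz function and $\Xi(y)$ is an ordered product of
elements $\exp(y_bY_{a(b)})$. Neither $\varrho$ nor $\Xi$ depends on the $Z_a$.

In exponential coordinates $\Xi$ is polynomial. For $q=\dim\G$ it is a
submersion at some point, because the $Y_a$ generate the Lie algebra (Krener
\cite{Kr}). Let $\mathfrak m$ be a non-zero maximal minor of $d\Xi$. Regard $Y$
as a right-invariant vector field. By Cramer's rule, there is a polynomial
vector field $U$, linear in $Y$, such that $d\Xi(U/\mathfrak m)=Y\circ\Xi$.

Let $\chi$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For
$\eta\le1$ put $\varrho_\eta=\varrho\,\chi(\mathfrak m/\eta)$. The sublevel set
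estimate for a polynomial gives $\|\varrho-\varrho_\eta\|_1\le C\eta^c$. By
integration by parts, the derivative in $s$ of
$$
R(\pi\exp sY)\int\varrho_\eta(y)R(\pi\Xi(y))\,dy
$$
has norm at most $\|{\rm div}(\varrho_\eta U/\mathfrak m)\|_1\le C\eta^{-2}$.
Hence $S:=R(\exp Z)-1$ satisfies
$\|S(TT^*)^q\|\le C\eta^c+C\delta\eta^{-2}$. Take $\eta=\delta^{1/3}$ and use
the inequality $\|ST\|^{2q}\le\|S\|^{2q-2}\|S(TT^*)^qS^*\|$, which follows from
Jensen's inequality for the spectral measure of $TT^*$.
\end{proof}

Write $R(\exp yX_j)=e^{iy\xi_j}$. The operators $\xi_j$ are self-adjoint on
$L^2(\cN)$ and have trivial kernels. Fix a real function
$\phi\in C_c^\infty(\R\setminus\{0\})$ such that
$\sum_{s\in\Z}\phi(e^s\xi)^2=1$ for $\xi\ne0$. For $\ell\in\Z^J$ and $s\in\R$
define
$$
T_\ell:=\phi(e^{\ell_J}\xi_J)\cdots\phi(e^{\ell_1}\xi_1),\qquad
\Theta_j(s):=\exp(-e^{2s}\xi_j^2).
$$
Such ordered products are used in the multi-parameter Littlewood--Paley theory
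of \cite{SS}. Summing first over $\ell_J$, then over $\ell_{J-1}$ and so on,
we get
\begin{equation}\label{isometry}
\sum_\ell T_\ell^*T_\ell=1.
\end{equation}

Both $\phi(e^s\xi_j)$ and $1-\Theta_j(s)$ are integrals of
$R(\exp ye^sX_j)-1$ against fixed Schwartz functions. Suppose that one of them
stands to the left of a product which contains $\phi(e^{s'}\xi_j)$ or
$\Theta_j(s')$. Then Lemma \ref{lem:smooth} bounds the norm by
$Ce^{-\varepsilon(s'-s)}$. Taking adjoints where needed and decreasing
$\varepsilon$, we obtain, uniformly in $s$,
\begin{gather}
\|T_\ell T_{\ell'}^*\|+\|T_\ell\Theta_j(s)T_{\ell'}^*\|
\le Ce^{-\varepsilon|\ell-\ell'|},\label{orth}\\
\|(1-\Theta_j(s))T_\ell^*\|\le Ce^{-\varepsilon(\ell_j-s)},\qquad
\|T_\ell\Theta_j(s)\|\le Ce^{-\varepsilon(s-\ell_j)}.\label{cut}
\end{gather}

Dimensions will be measured relative to the left action of $N$, see L\"uck
\cite[Chapter 1]{Lu}. For a positive operator $S$ on $L^2(\cN)$ commuting with
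this action, $\tr_NS$ is the usual trace of $1_\Omega S1_\Omega$. The definition
for $\ell^2(N\times\Lambda)$ is the same, with $\{e\}\times\Lambda$ in place of
$\Omega$. The dimension of a closed invariant subspace is the trace of its
projection. It is countably additive, and the domain of an injective bounded
equivariant map has dimension at most that of the target.

\begin{Lemma}\label{lem:count}
For $0<\eta\le1$, the spectral projection $Q$ of $T_\ell^*T_\ell$ corresponding
to $(\eta,\infty)$ satisfies $\tr_NQ\le C\eta^{-C}e^{-W(\ell)}$.
\end{Lemma}

\begin{proof}
Every $f$ in the range of $Q$ equals $T_\ell^*g$ with
$\|g\|\le\eta^{-1/2}\|f\|$. Take a basis of brackets which attains $W(\ell)$,
and replace each $X_j$ in it by $e^{\ell_j}X_j$. Let $O$ be the exponential of
the set of combinations of this basis with coefficients in $[-\delta,\delta]$.
Then $|O|\ge c\delta^{\dim\fn}e^{W(\ell)}$. By Lemma \ref{lem:smooth}, we may
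choose $\delta=c\eta^C$ so that $\|R(w)f-f\|\le\|f\|/2$ for all $w\in O$. The
average $S=|O|^{-1}\int_OR(w)dw$ then satisfies $\|Sf\|\ge\|f\|/2$ on the range
of $Q$. Hence $\tr_NQ\le4\tr_NS^*S=4/|O|$.
\end{proof}

Define the depth of a site $x\in\Z^k$ at the frequency $\ell$ by
$$
d_\ell(x):=\min_j(\ell_j-\alpha_j(x))^+.
$$
It is Lipschitz in $x$ and $1$-Lipschitz in $\ell$. Put $\beta=\varepsilon/10$
and introduce
\begin{gather*}
\|f\|_{x,\pm}^2:=\sum_\ell e^{\pm2\beta d_\ell(x)}\|T_\ell f\|^2,\qquad
[f]_x^2:=\sum_j\bigl\langle(1-\Theta_j(\alpha_j(x)))f,f\bigr\rangle.
\end{gather*}
The norms at $x$ and at $x+a$ are equivalent for a fixed $a$, and
$\|f\|^2\le\|f\|_{x,+}\|f\|_{x,-}$. By the spectral theorem, $[f]_x$ is
comparable to the supremum of $\|R(w)f-f\|$ over the factors \eqref{factors}.
So, for every sufficiently large compact set $O$,
\begin{equation}\label{modulus}
[f]_x\asymp\sup_{w\in O^x}\|R(w)f-f\|.
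\end{equation}

Let $I_x:\ell^2(N)\to L^2(\cN)$ be the isometry
$I_x\psi=\sum_v\psi(v)1_{v\Omega^x}$. For $g=(b,a)\in\Gamma$ set
$$
M_{x,g}:=I_xR(b^x)I_{x+a}^*.
$$

\begin{Lemma}\label{lem:local}
For every $g\in\Gamma$, $s\ge1$ and $\eta>0$, uniformly in $x$ and $f$,
\begin{align}
\|(M_{x,g}-1)f\|_{x,+}&\le C_g\|f\|_{x,-},\label{local}\\
\sum_{\ell:\,d_\ell(x)<s}\|T_\ell f\|^2
&\le C_{s,\eta}[f]_x^2+\eta\|f\|_{x,-}^2.\label{shallow}
\end{align}
\end{Lemma}

\begin{proof}
The operator $M=M_{x,g}$ has a doubly stochastic kernel $M(v,v')\le1$. It
vanishes unless $v^{-1}v'\in(\Omega^{-1}b\,\Omega^a)^x$. By Jensen's inequality
and \eqref{modulus},
\begin{equation}\label{M.mod}
\|(M-1)f\|+\|(M^*-1)f\|\le C_g[f]_x.
\end{equation}
For an integer $p\ge0$, call $\{\ell:p\le d_\ell(x)<p+1\}$ the $p$th layer. If
$\ell$ and $\ell'$ belong to it, then the geometric mean of \eqref{orth} and
\eqref{cut} gives
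$$
\|T_\ell(1-\Theta_j(\alpha_j(x)))T_{\ell'}^*\|
\le Ce^{-\varepsilon p/2}e^{-\varepsilon|\ell-\ell'|/2}.
$$
Consider a sum $f=\sum T_\ell^*f_\ell$ over the $p$th layer, with
$\sum\|f_\ell\|^2\le1$. Then $\|f\|\le1$ by \eqref{isometry}, and
$[f]_x\le Ce^{-\varepsilon p/4}$ by Schur's test. If $f'$ is a similar sum over
the layer $p'$, then \eqref{M.mod} yields
$$
|\langle(M-1)f,f'\rangle|\le Ce^{-\varepsilon\max(p,p')/4}
\le Ce^{-\varepsilon(p+p')/8}.
$$
Decompose an arbitrary $f$ into layers by \eqref{isometry}. As
$\beta<\varepsilon/8$, summation over $p$ and $p'$ proves \eqref{local}.

For \eqref{shallow}, it is enough to fix $j$ and sum over those $\ell$ for
which $\ell_j-\alpha_j(x)<s$. Let $\Theta=\Theta_j(\alpha_j(x)+s')$ with
$s'>s$. The spectral theorem gives $\|(1-\Theta)f\|^2\le e^{2s'}[f]_x^2$.
Further, $T_\ell\Theta f=\sum_{\ell'}T_\ell\Theta T_{\ell'}^*T_{\ell'}f$, and by
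\eqref{orth} and \eqref{cut}
$$
\|T_\ell\Theta T_{\ell'}^*\|e^{\beta d_{\ell'}(x)}
\le Ce^{\beta s-\varepsilon(s'-s)/2}e^{-(\varepsilon/2-\beta)|\ell-\ell'|}.
$$
Apply Schur's test and take $s'$ large.
\end{proof}

\section{Upper bound}
\label{sec:upper}

Let $H$ be the identity minus the transition operator of the walk on
$\ell^2(\Gamma)$. For $\psi\in\ell^2(\Gamma)$ put
$\Psi_x:=I_x\psi(\cdot,x)\in L^2(\cN)$. To a frequency $\ell$ attach the vector
$h(\ell)$ with coordinates
$$
h_i(\ell):=\min_{j:\,i(j)=i}\ell_j/c_j.
$$
The form \eqref{K} also makes sense for functions with values in a Hilbert
space. The next comparison loses nothing in the interior of the polytopes,
which is why it gives the sharp order.

\begin{Lemma}\label{lem:compare}
If $\gamma$ is small enough, then for all $\psi\in\ell^2(\Gamma)$
$$
\langle\psi,H\psi\rangle\ge\sum_\ell K_{h(\ell)}(T_\ell\Psi).
$$
\end{Lemma}

\begin{proof}
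For $g=(b,a)$ put
$$
G_{x,g}:=M_{x,g}\Psi_{x+a}-\Psi_x,\qquad
G'_{x,g}:=(1-M_{x,g})\Psi_{x+a}.
$$
Then $G_{x,g}$ is the image under $I_x$ of $\psi((\cdot,x)g)-\psi(\cdot,x)$, so
\begin{equation}\label{energy}
\langle\psi,H\psi\rangle=\frac12\sum_{x,g}\mu(g)\|G_{x,g}\|^2,\qquad
\Psi_{x+a}-\Psi_x=G_{x,g}+G'_{x,g}.
\end{equation}
Introduce the finite quantities
$$
\mathsf a^2:=\sum_x\|\Psi_x\|_{x,-}^2,\qquad
\mathsf b^2:=\frac12\sum_{x,g}\mu(g)\|G_{x,g}\|_{x,-}^2.
$$
They measure the mass and the energy near the walls. We first show that
$\mathsf a\le C\mathsf b$.

We have $G_{x,gg'}=G_{x,g}+M_{x,g}G_{x+a,g'}$. By \eqref{local}, $M_{x,g}$ is
bounded in the norm $\|\cdot\|_{x,-}$. The support of $\mu$ generates $\Gamma$,
so the first of the following bounds holds for every $g\in\Gamma$; the second
one is \eqref{local}:
\begin{equation}\label{GG}
\sum_x\|G_{x,g}\|_{x,-}^2\le C_g\mathsf b^2,\qquad
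\sum_x\|G'_{x,g}\|_{x,+}^2\le C_g\mathsf a^2.
\end{equation}
If $g=(b,0)$, then $G_{x,g}=-G'_{x,g}$, and \eqref{GG} gives
$\sum_x\|G_{x,g}\|^2\le C_g\mathsf{ab}$. The function $\Psi_x$ is constant on
the sets $v\Omega^x$. So \eqref{modulus} bounds $[\Psi_x]_x^2$ by
$C\sum_b\|G_{x,(b,0)}\|^2$, where $b$ runs over the finite set
$N\cap\Omega O\Omega^{-1}$. Together with \eqref{shallow}, this gives
\begin{equation}\label{wall}
\sum_{x,\ell:\,d_\ell(x)<s}\|T_\ell\Psi_x\|^2
\le C_{s,\eta}\mathsf{ab}+\eta\mathsf a^2.
\end{equation}

Fix $\ell$ and $s\ge1$, and write $u(x)=T_\ell\Psi_x$ and $d=d_\ell$. If
$d(x)\ge s$, choose $j$ attaining $d(x)$ and the sign for which
$\alpha_j(\pm z)\ge1$. Follow the points $x_p=x\pm pz$ up to the first index
$q$ with $d(x_q)<s$. For $p\le q$ we have $d(x_p)\le d(x)-p$, and thus
$$
e^{-\beta d(x)}\|u(x)\|\le e^{-\beta q}\|u(x_q)\|
+\sum_{p<q}e^{-\beta p}e^{-\beta d(x_p)}\|u(x_{p+1})-u(x_p)\|.
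$$
By Young's inequality, with $C$ independent of $s$,
$$
\sum_xe^{-2\beta d(x)}\|u(x)\|^2\le C\sum_{d(x)<s}\|u(x)\|^2
+C\sum_{d(x)\ge s}\sum_\pm e^{-2\beta d(x)}\|u(x\pm z)-u(x)\|^2.
$$
Sum this over $\ell$. Using \eqref{wall}, and then \eqref{energy} and
\eqref{GG} with $g=(e,\pm z)$, we get
$$
\mathsf a^2\le C_{s,\eta}\mathsf{ab}+C\mathsf b^2
+C(\eta+e^{-4\beta s})\mathsf a^2.
$$
Large $s$ and small $\eta$ now give $\mathsf a\le C\mathsf b$.

Write $w=e^{-2\beta d_\ell(x)}\le1$ and
$\sum'=\frac12\sum_{\ell,x,g}\mu(g)$. Since $1\ge(1+w)^{-1}+w/2$, it follows
from \eqref{isometry}, \eqref{energy}, \eqref{GG} and
$\mathsf a\le C\mathsf b$ that
\begin{align*}
\langle\psi,H\psi\rangle
&\ge{\sum}'\frac{\|T_\ell G_{x,g}\|^2}{1+w}+\frac{\mathsf b^2}2\\
&\ge{\sum}'\Bigl(\frac{\|T_\ell G_{x,g}\|^2}{1+w}
+\frac{\|T_\ell G'_{x,g}\|^2}{Cw}\Bigr)+c\,\mathsf a^2\\
&\ge{\sum}'\frac{\|T_\ell\Psi_{x+a}-T_\ell\Psi_x\|^2}{1+(1+C)w}+c\,\mathsf a^2.
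\end{align*}
For the function $t$ attached to $h(\ell)$, we have
$d_\ell\ge t^+\min_jc_j$, and $d_\ell=0$ outside $P(h(\ell))$. So the last
expression dominates $\sum_\ell K_{h(\ell)}(T_\ell\Psi)$ if $\gamma$ is small.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Fix $\gamma$ as in Lemma \ref{lem:compare}, and let $n$ be large and even. Let
$\varsigma$ be the spectral measure of $1-H$ at $\delta_e$. Since
$p_{n-1}\ge0$, the integral of $|s|^{n-1}$ over $[-1,0]$ does not exceed that
over $[0,1]$. Hence
$$
p_n\le2\int_0^1s^{n-1}\varsigma(ds)\le C\langle\delta_e,e^{-nH}\delta_e\rangle
=C\lim_{\Lambda}\frac{\tr_Ne^{-nH_\Lambda}}{|\Lambda|},
$$
where $\Lambda$ runs over growing cubes in $\Z^k$ and $H_\Lambda$ is the
compression of $H$ to $\ell^2(N\times\Lambda)$.

{\it Step 1: counting states.} Restrict the form $K_{h(\ell)}$ to functions
supported in $\Lambda$. Let $e_{\ell,a}$ be a real orthonormal eigenbasis, with
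non-decreasing eigenvalues $\lambda_{\ell,a}\ge\lambda_a(h(\ell))$. Fix
$0\le\lambda\le\gamma/2$. For $\psi\in\ell^2(N\times\Lambda)$ put
$$
\omega_{\ell,a}:=(1+n(\lambda-\lambda_{\ell,a}))^+,\qquad
f_{\ell,a}:=\sum_xe_{\ell,a}(x)\Psi_x.
$$
By Lemma \ref{lem:compare} and \eqref{isometry},
\begin{equation}\label{deficit}
n\langle\psi,(H-\lambda)\psi\rangle
\ge\|\psi\|^2-\sum_{\ell,a}\omega_{\ell,a}\|T_\ell f_{\ell,a}\|^2.
\end{equation}

Let $Q_\ell$ be the projection of Lemma \ref{lem:count} with the threshold
$\eta_\ell=\eta_0(1+\omega_{\ell,1})^{-2}$, and put
$T_\ell'=T_\ell(1-Q_\ell)$. Then $\|T_\ell'\|\le\eta_\ell^{1/2}$. Also,
$T_\ell'$ equals $T_\ell$ multiplied on the left by a spectral projection of
$T_\ell T_\ell^*$, so it inherits the first bound in \eqref{orth}. Taking the
geometric mean, we get
$$
(\omega_{\ell,1}\omega_{\ell',1})^{1/2}\|T_\ell'(T_{\ell'}')^*\|
\le C\eta_0^{1/2}e^{-\varepsilon|\ell-\ell'|/2}.
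$$
By Schur's test, we can fix $\eta_0$, independently of $n$, $\lambda$ and
$\Lambda$, so that $\sum_\ell\omega_{\ell,1}\|T_\ell'f\|^2\le\|f\|^2/2$ for
all $f$.

Suppose that $Q_\ell f_{\ell,a}=0$ whenever $\omega_{\ell,a}>0$. Then the sum
in \eqref{deficit} is at most
$$
\sum_\ell\omega_{\ell,1}\sum_a\|T_\ell'f_{\ell,a}\|^2
=\sum_x\sum_\ell\omega_{\ell,1}\|T_\ell'\Psi_x\|^2\le\|\psi\|^2/2.
$$
So no non-zero $\psi$ in the range of $1_{[0,\lambda]}(H_\Lambda)$ satisfies
all these constraints. The constraints are equivariant under $N$, and Lemma
\ref{lem:count} gives
$$
\tr_N1_{[0,\lambda]}(H_\Lambda)
\le C\sum_{\ell,a:\,\omega_{\ell,a}>0}(1+\omega_{\ell,1})^Ce^{-W(\ell)}.
$$
For $n>2/\gamma$, only terms with $\lambda_{\ell,a}<\gamma$ occur, and for them
$P(h(\ell))$ meets $\Lambda$.

Integrate against $ne^{-n\lambda}d\lambda$. The coefficient of $e^{-W(\ell)}$
coming from the index $a$ is at most
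$$
C(1+n(\lambda_{\ell,a}-\lambda_{\ell,1}))^Ce^{-n\lambda_{\ell,a}}
\le C'e^{-n(\lambda_{\ell,1}+\lambda_{\ell,a})/2}.
$$
For $\lambda>\gamma/2$ we use the trivial bound $|\Lambda|$ on the trace.
Altogether,
\begin{equation}\label{trace}
\tr_Ne^{-nH_\Lambda}\le|\Lambda|e^{-n\gamma/2}
+C\sum_{\ell:\,P(h(\ell))\cap\Lambda\ne\emptyset}e^{-W(\ell)}\zeta(h(\ell)),
\end{equation}
where
$$
\zeta(h):=\sum_{a:\,\lambda_a(h)<\gamma}e^{-n(\lambda_1(h)+\lambda_a(h))/2}.
$$

{\it Step 2: one polytope.} Put $L=n^{1/3}$ and $\sigma=h^\perp-Lh_*$. We claim
that, for all $h\in\cD$,
\begin{equation}\label{one.P}
e^{-V(h)}\zeta(h)\le C\exp\bigl(-\kappa L-c\dist(\sigma,\cC)-c|\sigma|/\sqrt L\bigr).
\end{equation}
By \eqref{size}, the sum $\zeta(h)$ has at most $C(1+V(h))^k$ terms. Consider
the compact set $\cK=\{h\in\cD\cap\cY:V(h)\le\kappa+1,\ \rho(h)\ge\rho_0\}$. By
Lemma \ref{lem:soft}, we may choose $\rho_0>0$ so that
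$n\lambda_1(h)\ge(\kappa+1)L$ whenever $\rho(h)<\rho_0L$ and $L$ is large.

If $h^\perp\in L\cK$, then the same lemma gives
$\zeta(h)\le Ce^{-nE(h)}(1+L^ke^{-cL})$. By \eqref{F.below},
$$
V(h)+nE(h)=LF(h/L)\ge\kappa L+c\dist(\sigma,\cC)+c|\sigma|^2/L,
$$
which implies \eqref{one.P}. If $h^\perp\notin L\cK$, then
$$
V(h)+n\lambda_1(h)\ge\max(V(h),(\kappa+1)L)\ge\kappa L+c(V(h)+L).
$$
As $|\sigma|\le C(V(h)+L)$ by \eqref{size}, we get \eqref{one.P} again.

{\it Step 3: summation.} By \eqref{nj},
$$
W(\ell)-V(h(\ell))\ge\sum_j\bigl(\ell_j-c_jh_{i(j)}(\ell)\bigr),
$$
and all the terms on the right are non-negative. So the sum of
$e^{V(h(\ell))-W(\ell)}$ over those $\ell$ for which $h(\ell)$ lies in a given
unit cube is bounded by a constant.

Tile $\R^m$ by products of unit cubes in $\cY$ and in its orthogonal
complement. By \eqref{size}, over a given point $h^\perp$ at most
$C(|\Lambda|^{1/k}+|h^\perp|)^k$ tiles contain a vector whose polytope meets
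$\Lambda$. Substitute \eqref{one.P} into \eqref{trace}, divide by $|\Lambda|$
and let $\Lambda$ grow. Dominated convergence yields
$$
p_n\le Ce^{-n\gamma/2}
+Ce^{-\kappa L}\int_\cY e^{-c\dist(\sigma,\cC)-c|\sigma|/\sqrt L}\,d\sigma.
$$
The integral only increases if $\cC$ is replaced by its linear span, which has
dimension $\nu$. Hence it is $O(L^{\nu/2})=O(n^{\nu/6})$, and \eqref{main}
follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A}
Alexopoulos, G. (1992)
A lower estimate for central probabilities on polycyclic groups.
{\it Canad. J. Math.} {\bf 44}, 897--910.

\bibitem{AC}
Andrews, B., Clutterbuck, J. (2011)
Proof of the fundamental gap conjecture.
{\it J. Amer. Math. Soc.} {\bf 24}, 899--916.

\bibitem{BW}
Bartholdi, L., Woess, W. (2005)
Spectral computations on lamplighter groups and Diestel--Leader graphs.
{\it J. Fourier Anal. Appl.} {\bf 11}, 175--202.

\bibitem{BPS}
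Bendikov, A., Pittet, C., Sauer, R. (2012)
Spectral distribution and $L^2$-isoperimetric profile of Laplace operators on groups.
{\it Math. Ann.} {\bf 354}, 43--72.

\bibitem{BL}
Brascamp, H. J., Lieb, E. H. (1976)
On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems,
including inequalities for log concave functions, and with an application to
the diffusion equation.
{\it J. Funct. Anal.} {\bf 22}, 366--389.

\bibitem{Ca}
Cartwright, D. I. (1989)
On the asymptotic behaviour of convolution powers of probabilities on discrete groups.
{\it Monatsh. Math.} {\bf 107}, 287--290.

\bibitem{Ch}
Christ, M. (1985)
Hilbert transforms along curves. I. Nilpotent groups.
{\it Ann. of Math.} {\bf 122}, 575--596.

\bibitem{Co}
Colesanti, A. (2005)
Brunn--Minkowski inequalities for variational functionals and related problems.
{\it Adv. Math.} {\bf 194}, 105--140.

\bibitem{CGP}
Coulhon, T., Grigor'yan, A., Pittet, C. (2001)
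A geometric approach to on-diagonal heat kernel lower bounds on groups.
{\it Ann. Inst. Fourier} {\bf 51}, 1763--1827.

\bibitem{DV}
Donsker, M. D., Varadhan, S. R. S. (1979)
On the number of distinct sites visited by a random walk.
{\it Comm. Pure Appl. Math.} {\bf 32}, 721--747.

\bibitem{Gerl}
Gerl, P. (1981)
A local central limit theorem on some groups.
In {\it The First Pannonian Symposium on Mathematical Statistics},
Lecture Notes in Statist. {\bf 8}, 73--82. Springer, New York.

\bibitem{GT}
Gilbarg, D., Trudinger, N. S. (1983)
{\it Elliptic Partial Differential Equations of Second Order}, 2nd Ed.,
Springer, Berlin.

\bibitem{Go}
Goldie, C. M. (1991)
Implicit renewal theory and tails of solutions of random equations.
{\it Ann. Appl. Probab.} {\bf 1}, 126--166.

\bibitem{HS}
Hebisch, W., Saloff-Coste, L. (1993)
Gaussian estimates for Markov chains and random walks on groups.
{\it Ann. Probab.} {\bf 21}, 673--709.

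\bibitem{J}
Jerison, D. (1996)
The direct method in the calculus of variations for convex bodies.
{\it Adv. Math.} {\bf 122}, 262--279.

\bibitem{Ko}
Korshunov, D. (2016)
A look at perpetuities via asymptotically homogeneous in space Markov chains.
Preprint, arXiv.

\bibitem{Kr}
Krener, A. J. (1974)
A generalization of Chow's theorem and the bang-bang theorem to nonlinear
control problems.
{\it SIAM J. Control} {\bf 12}, 43--52.

\bibitem{Lu}
L\"uck, W. (2002)
{\it $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}.
Springer, Berlin.

\bibitem{PS2000}
Pittet, C., Saloff-Coste, L. (2000)
On the stability of the behavior of random walks on groups.
{\it J. Geom. Anal.} {\bf 10}, 713--737.

\bibitem{PS2003}
Pittet, C., Saloff-Coste, L. (2003)
Random walks on finite rank solvable groups.
{\it J. Eur. Math. Soc.} {\bf 5}, 313--342.

\bibitem{R}
Revelle, D. (2003)
Heat kernel asymptotics on the lamplighter group.
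{\it Electron. Comm. Probab.} {\bf 8}, 142--154.

\bibitem{RS}
Ricci, F., Stein, E. M. (1988)
Harmonic analysis on nilpotent groups and singular integrals. II.
Singular kernels supported on submanifolds.
{\it J. Funct. Anal.} {\bf 78}, 56--84.

\bibitem{SS}
Stein, E. M., Street, B. (2013)
Multi-parameter singular Radon transforms II: The $L^p$ theory.
{\it Adv. Math.} {\bf 248}, 736--783.

\bibitem{T}
Tessera, R. (2013)
Isoperimetric profile and random walks on locally compact solvable groups.
{\it Rev. Mat. Iberoam.} {\bf 29}, 715--737.

\end{thebibliography}
\end{document}
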